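# Wave operators on $\mathbb Z^d$, $d\ge2$, are bounded only on $\ell^2$, but the sharp dispersive estimate holds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H=-\Delta+V$ on $\mathbb Z^d$, $d\ge 2$, where $V\neq0$ is real and summable (with an arbitrarily small power weight if $d=2$). We prove that the wave operators are unbounded on $\ell^p$ for every $p\ne2$, in contrast with the known results on $\mathbb R^d$ and on $\mathbb Z$. The reason is that $\ell^p$ boundedness forces scattering to conserve a second quantity besides the energy. We also prove that, if the continuous spectrum is regular, the sharp estimate $\|e^{-itH}P_{ac}\|_{\ell^1\to\ell^\infty}\lesssim\langle t\rangle^{-d/3}$ nevertheless holds in every dimension $d\geq2$.

## 1. Introduction

Let $H_0=-\Delta=h(D)$ on $\ell^2(\mathbb Z^d)$, where $h(\xi)=\sum_i(2-2\cos\xi_i)$. Its spectrum is $[0,4d]$ and its thresholds are $\mathcal T=\{0,4,\dots,4d\}$. For real $V$ put
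$$H=H_0+V,\qquad W_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{itH}e^{-itH_0},\qquad S=W_+^*W_-.$$
The free group satisfies $\|e^{-itH_0}\|_{\ell^1\to\ell^\infty}\asymp\langle t\rangle^{-d/3}$ [SK]. We consider two basic questions. Are $W_\pm$ bounded on $\ell^p$? Does $e^{-itH}P_{ac}$ decay at the free rate?

### Previous results

*Wave operators.* Yajima [Ya] proved $L^p$ boundedness on $\mathbb R^d$, $d\ge3$, under regularity and decay assumptions. Cuccagna [Cu] proved boundedness on $\ell^p(\mathbb Z)$ for $1<p<\infty$. Huang and Yao [HY] treated $\Delta^2+V$ on $\mathbb Z$, and describe Cuccagna's theorem as the only earlier lattice result. Hoshiya and Taira [HT] proved unboundedness for $p\neq2$ of modified wave operators on $\mathbb R$, where the cause is slow decay of the potential.

*Dispersion.* On $\mathbb Z$ the $t^{-1/3}$ estimate is due to Pelinovsky and Stefanov [PS], and was improved by Egorova, Kopylova and Teschl [EKT]. In higher dimensions, decay between weighted $\ell^2$ spaces is known:

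- on $\mathbb Z^2$, by Komech, Kopylova and Vainberg [KKV];
- on $\mathbb Z^3$, by Kopylova [Ko];
- on $\mathbb Z^3$ with singular thresholds allowed, by Chen, Huang and Yao [CHY], for $|V|\lesssim\langle x\rangle^{-11-\epsilon}$.

For uniform resolvent and smoothing estimates see [KM, TT, Ch]. To my knowledge, both questions were open for $d\ge2$.

### Results

We use two classes of potentials.

- **(A)** $V\in\ell^1$ if $d\ge3$, and $\langle x\rangle^\beta V\in\ell^1$ for some $\beta>0$ if $d=2$.
- **(B)** $|V(x)|\lesssim\langle x\rangle^{-1-\epsilon}$ for some $\epsilon>0$.

**Theorem 1.** *Let $d\ge2$ and $V\ne0$. Assume one of the following.*

*(a) $V$ satisfies (A).*

*(b) $V$ satisfies (B) and does not change sign outside a finite set.*

*(c) $V=cV_1$, where $V_1$ satisfies (B) and $c\in\mathbb R$ lies outside a certain discrete set depending on $V_1$.*

*Then none of $W_+,W_-,S$ is bounded on $\ell^p(\mathbb Z^d)$ for any $p\in[1,\infty]\setminus\{2\}$.*

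There is no spectral assumption, and the theorem includes every nonzero finitely supported potential. By Marcinkiewicz interpolation, weak-type bounds fail too. The mechanism is the following conservation law.

**Theorem 2.** *Let $h$ be any smooth real function on $\mathbb T^d$, let $H_0=h(D)$, and set*
$$q=\nabla h\cdot(\nabla^2h)^{-1}\nabla h .$$
*Assume that $\mathcal G=\{\det\nabla^2h\ne0,\ q\ne0\}$ has full measure. Let $H$ be any self-adjoint operator for which $W_\pm$ exist. If one of $W_+,W_-,S$ is bounded on $\ell^p$ for some $p\ne2$, then $S$ commutes with the spectral projections of $q(D)$.*

For the Euclidean symbols $|\xi|^{2m}$, and for the Laplacian on $\mathbb Z$, $q$ is a function of $h$. The law then reduces to conservation of energy, which is consistent with the positive results above.

Put $v=|V|^{1/2}$, $R_0(z)=(H_0-z)^{-1}$ and $R(z)=(H-z)^{-1}$. For dispersion we assume:

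- **(R)** $vR(z)v$ is uniformly bounded for nonreal $z$ in a complex neighbourhood of $[0,4d]$.

This is the usual exclusion of eigenvalues and resonances from the continuous spectrum. At thresholds it is the "nonsingular case" of [KKV]. It holds, for example, for small $\|V\|_1$ if $d\ge3$, and for every $V=c\delta_0$ if $d=2$. Some such condition is needed: a threshold resonance on $\mathbb Z^3$ gives the resolvent a $|z|^{-1/2}$ singularity [CHY], which is incompatible with $t^{-1}$ decay.

**Theorem 3.** *Let $d\ge2$, and assume (A) and (R). Then*
$$\|e^{-itH}P_{ac}(H)\|_{\ell^1\to\ell^\infty}\asymp\langle t\rangle^{-d/3},\qquad t\in\mathbb R.$$

Two cases are not treated. Theorem 3 says nothing when (R) fails. For potentials in (B) not covered by (a)–(c), we prove only that $\ell^p$ boundedness for some $p\neq2$ would force $S=1$.

### Method

We use the scheme of Ito and Jensen [IJ], based on Jensen and Nenciu [JN]. On $\ell^2(\operatorname{supp}V)$ let $U=\operatorname{sgn}V$ and $M(z)=U+vR_0(z)v$. Then
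$$R=R_0-R_0vM^{-1}vR_0,\qquad M^{-1}=U-UvRvU.\tag{1}$$
At a threshold one splits off the finite-rank singular part of $M$ and inverts relative to its range.

On $\mathbb Z^2$ the slowest-decaying waves have exactly the threshold energy $4$, and this splitting removes a logarithmic loss in Theorem 3. It also controls the perturbation determinant in Theorem 1. Theorem 2 adapts Fefferman's Kakeya argument for the ball multiplier [F]. The use of Wiener's lemma for dispersion follows [BG, EKT].

Fourier transforms on $\mathbb Z^d$ are unitary, and inner products are linear in the second argument.

## 2. Proof of Theorem 2

We need a version of the Besicovitch construction; compare Keich [Ke].

**Lemma 4.** *Let $Y_1,Y_2\subset\mathbb R$ be disjoint compact intervals and let $C_1>0$. There are $c,C>0$ such that for every $n\ge1$, with $\delta=2^{-n}$, there are $2^n$ affine functions $L_j$ satisfying:*

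1. *for $s\in Y_1$, the numbers $L_j(s)$ are $c\delta$-separated;*
2. *for $s\in Y_2$, the $C_1\delta$-neighbourhood of $\{L_j(s)\}_j$ has measure at most $C/n$.*

*Proof.* After an affine change of $s$, we have $Y_2\subset[0,b]$ with $b<1$, and $Y_1\subset[1+c,\infty)$. For $a\in\{0,1\}^n$ put
$$L_a(s)=\sum_{k=1}^na_k2^{-k}(s-k/n).$$
Let $s\in Y_1$, and let $a,a'$ first differ at index $k$. Then
$$|L_a(s)-L_{a'}(s)|\ge(s-k/n)\Big(2^{-k}-\sum_{k<i\le n}2^{-i}\Big)\ge c\delta.$$
Let $s\in Y_2$ and $k=\lfloor ns\rfloor$. The sum of the first $k$ terms takes at most $2^k$ values. The rest is bounded by $\sum_{i>k}2^{-i}(i-k)/n=2^{1-k}/n$. So the measure in (2) is at most $4/n+2C_12^{-(1-b)n}$. ∎

**Proposition 5.** *Let $h$ be as in Theorem 2. Let $T$ be bounded on $\ell^2$ and on $\ell^p$ for some $p\ne2$. If $e^{itH_0}Te^{-itH_0}\to T_\infty$ weakly as $t\to+\infty$, then $T_\infty$ commutes with the spectral projections of $q(D)$.*

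*Proof.* By taking adjoints and interpolating, we may assume $2<p<\infty$. The limit $T_\infty$ commutes with $e^{itH_0}$, and hence with functions of $H_0$.

**Step 1: coordinates.** Near a point of $\mathcal G$, the map $\xi\mapsto y=\nabla h(\xi)\ne0$ is a diffeomorphism. Write $y=e^r\omega$ with $|\omega|=1$. At fixed $\omega$,
$$\partial_rh=\nabla h\cdot(\nabla^2h)^{-1}y=q\ne0.$$
So $(\lambda,\omega)$, with $\lambda=h(\xi)$, are local coordinates, and
$$r=\rho(\lambda,\omega),\qquad\partial_\lambda\rho=1/q.$$
A *patch* is an open coordinate box $I\times O$ that is relatively compact in such a chart.

Take patches $\Omega_1,\Omega_2$ on which $1/q$ takes values in disjoint compact intervals $Y_1,Y_2$. Let $\hat f\in C_c^\infty(\Omega_1)$ and $\hat g\in C_c^\infty(\Omega_2)$. We claim that
$$\langle g,T_\infty f\rangle=0.\tag{2}$$
This suffices. Partitions of unity and density then show that $T_\infty$ commutes with $1_{\{q<a\}}(D)$ whenever $\{q=a\}$ is null, which holds for all but countably many $a$.

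**Step 2: an inequality in velocity space.** For $\hat u$ smooth and supported in a patch, define
$$u^\sharp(\nabla h(\xi))=|\hat u(\xi)|\,|\det\nabla^2h(\xi)|^{-1/2}$$
for $\xi$ in the patch, and $u^\sharp=0$ elsewhere. Stationary and nonstationary phase give, uniformly in $x\in\mathbb Z^d$ and $t\ge1$,
$$|e^{-itH_0}u(x)|=t^{-d/2}u^\sharp(x/t)+O_u\big(t^{-d/2-1}\langle x/t\rangle^{-d-1}\big).$$

Take finitely many such functions $f_j,g_j$ and numbers $t_j>0$. Put $f_j^\nu=e^{-i\nu t_jH_0}f_j$, and similarly for $g_j^\nu$. The Marcinkiewicz–Zygmund and Hölder inequalities give
$$\Big|\sum_j\langle g_j^\nu,Tf_j^\nu\rangle\Big|\le C\Big\|\Big(\sum_j|f_j^\nu|^2\Big)^{1/2}\Big\|_{\ell^p}\Big\|\Big(\sum_j|g_j^\nu|^2\Big)^{1/2}\Big\|_{\ell^{p'}}.$$
Define
$$F_f(y)=\Big(\sum_jt_j^{-d}f_j^\sharp(y/t_j)^2\Big)^{1/2},$$
and likewise $F_g$. By Riemann sums, the first norm above is $\nu^{d/p-d/2}(\|F_f\|_{L^p}+o(1))$ as $\nu\to\infty$, and similarly for the second. The powers of $\nu$ cancel, so
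$$\Big|\sum_j\langle g_j,T_\infty f_j\rangle\Big|\le C\|F_f\|_{L^p(\mathbb R^d)}\|F_g\|_{L^{p'}(\mathbb R^d)},\tag{3}$$
where $C$ depends only on $T$ and $p$.

**Step 3: compression.** Since $H_0$ is absolutely continuous, there is $k\in L^1(\mathbb R)$ with
$$\langle g,T_\infty\varphi(H_0)f\rangle=\int\varphi k$$
for all bounded Borel $\varphi$. It vanishes outside the intersection of the energy intervals of the two patches. Let $\lambda_0$ be a Lebesgue point of $k$ in that intersection.

Fix $n$. Take $L_j(s)=\kappa_j+\mu_js$ from Lemma 4, with $C_1=1+\max_{Y_1\cup Y_2}|s|$. Fix a real $\varphi\in C_c^\infty(-1,1)$ with $\int\varphi^2=1$. For small $\varepsilon>0$ set
$$\varphi_j(\lambda)=\varphi\Big(\frac{\lambda-\lambda_0-\varepsilon\mu_j}{\varepsilon\delta}\Big),\quad f_j=\varphi_j(H_0)f,\quad g_j=\varphi_j(H_0)g,\quad t_j=e^{\varepsilon\kappa_j}.$$
As $\varepsilon\to0$, the left side of (3) is $|\sum_j\int\varphi_j^2k|=\varepsilon(|k(\lambda_0)|+o(1))$.

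Below, $\varepsilon$ is small depending on $n$, and constants are independent of both. Each summand of $F_f^2$ or $F_g^2$ is bounded by a constant. On the support of the $j$th summand, $y=e^r\omega$ satisfies
$$r=\varepsilon\kappa_j+\rho(\lambda,\omega),\qquad|\lambda-\lambda_0-\varepsilon\mu_j|\le\varepsilon\delta,$$
where $\rho$ belongs to the relevant patch. Put $s(\omega)=\partial_\lambda\rho(\lambda_0,\omega)$. Taylor's formula gives
$$\Big|\frac{r-\rho(\lambda_0,\omega)}{\varepsilon}-L_j(s(\omega))\Big|\le C_1\delta.$$
Since $dy\asymp dr\,d\omega$, each support has measure $O(\varepsilon\delta)$. Hence $\|F_f\|_2^2+\|F_g\|_2^2\lesssim\varepsilon$.

For $f$ we have $s(\omega)\in Y_1$, so the supports have bounded overlap. Thus $F_f\lesssim1$ and $\|F_f\|_p\lesssim\varepsilon^{1/p}$.

For $g$ we have $s(\omega)\in Y_2$, so $F_g$ is supported on a set of measure $O(\varepsilon/n)$. By Hölder's inequality,
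$$\|F_g\|_{p'}\lesssim\varepsilon^{1/2}(\varepsilon/n)^{1/p'-1/2}.$$

Divide (3) by $\varepsilon$ and let $\varepsilon\to0$. This gives $|k(\lambda_0)|\lesssim n^{-(1/p'-1/2)}$. Letting $n\to\infty$ shows that $k=0$ almost everywhere, which proves (2). ∎

*Proof of Theorem 2.* By the intertwining property, as $t\to+\infty$,
$$\langle e^{-itH_0}g,W_-e^{-itH_0}f\rangle=\langle e^{itH}e^{-itH_0}g,W_-f\rangle\to\langle g,Sf\rangle.$$
So Proposition 5 applies to $T=W_-$ with $T_\infty=S$. It also applies to $T=S$, which commutes with $H_0$. For $T=W_+$, apply it to the symbol $-h$; the limit is then $S^*$. ∎

## 3. The operator $M$

From now on $h$ is the symbol of $-\Delta$ and $d\ge2$. Put
$$K_t(x)=(e^{-itH_0}\delta_0)(x),\qquad G_x(z)=R_0(z)(x,0)=i\int_0^\infty e^{itz}K_t(x)\,dt\quad(\operatorname{Im}z>0).$$
Real arguments denote boundary values from above.

We have $|K_t(x)|=\prod_i|J_{x_i}(2t)|$. The Bessel bounds of Landau and Krasikov (see [KM]) give, uniformly in $n\in\mathbb Z$ and $t\ge1$,
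$$|J_n(2t)|\lesssim\min\big(t^{-1/3},\ t^{-1/4}\,\big|2t-|n|\big|^{-1/4}\big).\tag{4}$$
Hence $\int_L^{2L}J_n(2t)^2dt\lesssim\min(1,L/\langle n\rangle)^{1/2}$ for $L\ge1$. Apply Cauchy–Schwarz to two of the factors, one of them having the largest $|x_i|$. This yields
$$|K_t(x)|\lesssim\langle t\rangle^{-d/3},\qquad\int_L^{2L}|K_t(x)|\,dt\lesssim L^{-(d-2)/3}\min(1,L/\langle x\rangle)^{1/4}.\tag{5}$$

### A Wiener algebra

For $F(\lambda)=\int e^{it\lambda}\check F(t)\,dt$ define
$$\|F\|_*=\|\check F\|_{L^1},\qquad\|F\|_{(\alpha)}=\|F\|_*+\sup_t\langle t\rangle^\alpha|\check F(t)|.$$
Let $\mathcal A_\alpha$ be the space on which the second norm is finite. In a convolution of $n$ functions evaluated at $t$, one argument has modulus at least $|t|/n$. Therefore
$$|(F_1\cdots F_n)^\vee(t)|\le\sum_i\ \sup_{|s|\ge|t|/n}|\check F_i(s)|\prod_{k\ne i}\|F_k\|_*.\tag{6}$$
In particular, $\mathcal A_\alpha$ is an algebra containing $C_c^\infty$.

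For vectors and matrices, we take the norm of each entry and then the $\ell^2$ sum over entries. Products remain bounded, as does multiplication by $U$ or by a constant Hilbert–Schmidt matrix. A matrix function $F$ is *admissible at $\lambda_0$* if $F-U$ agrees near $\lambda_0$ with a matrix in $\mathcal A_\alpha$.

**Lemma 6.** *If $F$ is admissible at $\lambda_0$ and $F(\lambda_0)$ is invertible, then $F^{-1}$ is admissible at $\lambda_0$.*

*Proof.* We may assume $\lambda_0=0$ and $F-U\in\mathcal A_\alpha$. Note that $F(0)^{-1}-U$ is Hilbert–Schmidt. Take $\phi\in C_c^\infty$ equal to $1$ near $0$, and put
$$E(\lambda)=\phi(\lambda/r)F(0)^{-1}(F(0)-F(\lambda))\in\mathcal A_\alpha.$$
For scalar $f$,
$$\|\phi(\cdot/r)(f-f(0))\|_*\le\int|\check f(s)|\,\|\check\phi(\cdot-rs)-\check\phi\|_{L^1}\,ds.$$
By dominated convergence, $\|E\|_*\le1/2$ for small $r$. By (6), $\|E^n\|_{(\alpha)}\le n^{1+\alpha}2^{1-n}\|E\|_{(\alpha)}$. Finally, $F^{-1}=(1+\sum_{n\ge1}E^n)F(0)^{-1}$ near $0$. ∎

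### The threshold expansion

Assume (A). If $d\ge3$, then (5) gives
$$\sup_x\|G_x\|_{(d/3)}<\infty.\tag{7}$$
So $M$ is admissible everywhere with $\alpha=d/3$, and $M-U$ is Hilbert–Schmidt continuous on the closed upper half-plane.

For $d=2$, let $\Theta=\{0,\pi\}^2$ be the critical set of $h$. For $\theta\in\Theta$ put $e_\theta(x)=e^{i\theta\cdot x}\in\{\pm1\}$.

**Lemma 7.** *Let $d=2$ and assume (A). There is $\alpha\in(2/3,1)$ with the following properties. Away from $\mathcal T$, $M$ is admissible and $M-U$ is Hilbert–Schmidt continuous up to the real axis. Near $\tau\in\mathcal T$, for $\operatorname{Im}z\ge0$,*
$$M(z)=\Lambda(z)B+M_\tau(z),\qquad\Lambda(z)=\log(z-\tau),\qquad B=c_\tau\sum_{\theta\in\Theta,\ h(\theta)=\tau}\langle ve_\theta,\cdot\rangle ve_\theta,\tag{8}$$
*with $c_\tau\ne0$. Here $M_\tau$ is admissible at $\tau$, and $M_\tau-U$ is Hilbert–Schmidt continuous, including at $\tau$. Moreover $|G_x(z)|\lesssim\langle x\rangle^{\beta/2}+|\Lambda(z)|$ near $\tau$.*

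*Proof.* Apply stationary phase with phase $h$ and amplitude $e^{ix\cdot\xi}$. For $t\ge1$ and a fixed $m$,
$$K_t(x)=t^{-1}\sum_{\theta\in\Theta}\gamma_{h(\theta)}e_\theta(x)e^{-ith(\theta)}+r_t(x),\qquad|r_t(x)|\lesssim\langle x\rangle^mt^{-2},$$
where $(\gamma_0,\gamma_4,\gamma_8)=(-i,1,i)/4\pi$. Set $r_t=K_t$ for $0\le t<1$.

By (5), we also have $|r_t(x)|\lesssim\langle t\rangle^{-2/3}$ and $\int_L^{2L}|r_t(x)|\,dt\lesssim1$. Choose $0<\eta<1/4$ with $m\eta\le\beta/2$, and put $\alpha=2/3+4\eta/3$. Geometric means of these bounds give
$$|r_t(x)|\lesssim\langle x\rangle^{\beta/2}\langle t\rangle^{-\alpha},\qquad\int_L^{2L}|r_t(x)|\,dt\lesssim\langle x\rangle^{\beta/2}L^{-\eta}.$$
So the contribution of $r_t$ to $G_x$ has $\mathcal A_\alpha$ norm $O(\langle x\rangle^{\beta/2})$.

All the claims now follow from two facts. First, $\sum_{a,b}|V(a)V(b)|\langle a-b\rangle^\beta<\infty$. Second, $\int_1^\infty e^{itw}t^{-1}dt+\log w$ extends to an entire function of $w$. ∎

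## 4. Proof of Theorem 1

Give $\Sigma_\lambda=\{h=\lambda\}$ the measure $d\sigma/|\nabla h|$, and let $Z(\lambda)f=\widehat{vf}|_{\Sigma_\lambda}$. We use the following standard facts of trace-class and smooth scattering theory [Y, Chapters 4–8].

Under (A) or (B), $W_\pm$ exist. For almost every $\lambda\in(0,4d)$, the operators $Z(\lambda)$ and $M(\lambda)-U$ are compact, $M(\lambda)$ is invertible, and $S$ acts on $L^2(\Sigma_\lambda)$ as
$$S(\lambda)=1-2\pi i\,Z(\lambda)M(\lambda)^{-1}Z(\lambda)^*.\tag{9}$$
Under (B), $Z$ and $M$ are locally Hölder continuous off $\mathcal T$, with $Z$ and $M-U$ compact there. The required input is the Sobolev trace theorem. For $V\in\ell^1$, the Birman–Krein formula states that
$$\det S(\lambda)=\frac{\mathcal D(\lambda-i0)}{\mathcal D(\lambda+i0)}\quad\text{a.e.},\qquad\mathcal D(z)=\det(1+VR_0(z)).\tag{10}$$

**Boundedness implies $S=1$.** Here $q=2\sum_i\sin^2\xi_i/\cos\xi_i$, so $\mathcal G$ has full measure. Since $d\ge2$, we can compute
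$$\partial_1h\,\partial_2q-\partial_2h\,\partial_1q=4\sin\xi_1\sin\xi_2\,(\sec^2\xi_2-\sec^2\xi_1),$$
which is nonzero almost everywhere. By the coarea formula, for almost every $\lambda$ all level sets of $q|_{\Sigma_\lambda}$ are null. Thus multiplication by $q$ on $L^2(\Sigma_\lambda)$ has no eigenvalues.

Suppose one of $W_\pm,S$ is bounded on some $\ell^p$ with $p\ne2$. By Theorem 2, for almost every $\lambda$ the compact operator $A=S(\lambda)-1$ commutes with the spectral projections of $q|_{\Sigma_\lambda}$. If $A\ne0$, an eigenspace of $A^*A$ with positive eigenvalue is finite-dimensional and reduces $q$. This produces an eigenvalue of $q$, a contradiction. Hence $S=1$.

It remains to show that $S\ne1$ in each of the three cases.

**Case (a).** For finitely supported $V$ this also follows from [IK]. Write
$$\mathcal D(z)=\det(UM(z))=e^{G_0(z)\sum V}\,{\det}_2(UM(z)).$$
By Section 3 and the identity $\mathcal D(\bar z)=\overline{\mathcal D(z)}$, this function is continuous up to the real axis from both sides, except at $\mathcal T$ when $d=2$.

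Near such a threshold, $\det(UM_\tau(z)+wUB)$ is a polynomial in $w$ of degree at most $\operatorname{rank}B\le2$. For $|w|\le1$, the operator $UM_\tau(z)+wUB-1$ has bounded trace and bounded Hilbert–Schmidt norm. So the polynomial is bounded on the unit disc, and its coefficients are bounded. Taking $w=\Lambda(z)$ gives $\mathcal D(z)=O(\log^2|z-\tau|)$.

Suppose $S=1$. By (10) the two boundary values of $\mathcal D$ agree. By Morera's theorem, $\mathcal D$ is holomorphic off $\mathcal T$, and the bounds above make these singularities removable. Since $\mathcal D\to1$ at infinity, $\mathcal D\equiv1$.

Expanding $\mathcal D'/\mathcal D=\operatorname{tr}(R_0-R)$ at infinity now gives
$$0=\operatorname{tr}(H-H_0)=\sum V,\qquad0=\operatorname{tr}(H^2-H_0^2)=4d\sum V+\sum V^2.$$
Thus $V=0$, a contradiction.

**Case (b).** By (a) we may assume that $\operatorname{supp}V$ is infinite. Suppose $S=1$. Choose $\lambda\in(0,2)$ at which (9) holds with $S(\lambda)=1$. Let $\Pi$ be the orthogonal projection onto $\overline{\operatorname{Ran}Z(\lambda)^*}$. Then $\Pi M(\lambda)^{-1}\Pi=0$. The sign assumption gives $M(\lambda)^{-1}=\pm1+\text{compact}$. So $\Pi$ is compact, and $Z(\lambda)$ has finite rank.

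However, $\operatorname{Ran}Z(\lambda)$ contains $e^{-ix\cdot\xi}|_{\Sigma_\lambda}$ for every $x\in\operatorname{supp}V$. These functions have equal norms. Their inner products tend to zero as $|x-x'|\to\infty$, because $\Sigma_\lambda$ has nonvanishing curvature for $\lambda<2$. They therefore span an infinite-dimensional space, a contradiction.

**Case (c).** Let $Z,U,v$ now refer to $V_1$. We first show that $Z(\lambda_0)UZ(\lambda_0)^*\ne0$ for some $\lambda_0\in(0,4d)\setminus\mathcal T$.

Suppose not, and let $h(\xi_0)\notin\mathcal T$. Near $(\xi_0,-\xi_0)$, the map $(\xi,\eta)\mapsto(\xi-\eta,\,h(\xi)-h(\eta))$ is a submersion. Test $ZUZ^*=0$ against smooth functions supported near $\pm\xi_0$, and integrate in $\lambda$. This shows that the pullback distribution $\hat V_1(\xi-\eta)\,\delta(h(\xi)-h(\eta))$ vanishes near $(\xi_0,-\xi_0)$. Hence $\hat V_1=0$ near $2\xi_0$.

Consequently, $2\xi\in\operatorname{supp}\hat V_1$ implies $h(\xi)\in4\mathbb Z$. Replacing $\xi_i$ by $\xi_i+\pi$ preserves $2\xi$ and changes $h$ by $4\cos\xi_i$, so every $\cos\xi_i$ is an integer. Thus $\hat V_1$ has finite support. Then $V_1$ is a finite sum of polynomials times characters. It tends to zero, so it vanishes, a contradiction.

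For $V=cV_1$, formula (9) becomes
$$S(\lambda)-1=-2\pi i\,c\,Z(\lambda)\big(U+c\,vR_0(\lambda)v\big)^{-1}Z(\lambda)^*.$$
At $\lambda_0$, the right side is meromorphic in $c\in\mathbb C$ by the analytic Fredholm theorem, and its derivative at $c=0$ is nonzero. So outside a discrete set of $c$, the inverse exists and the right side is nonzero. By continuity the same holds for $\lambda$ near $\lambda_0$. Hence $S\ne1$. ∎

## 5. Proof of Theorem 3

### 5.1 Reduction, and the case $d\ge3$

Let $u_y$ be the vector $u_y(a)=v(a)G_{a-y}$, and put
$$X_{xy}=u_x^{\mathsf T}M^{-1}u_y.$$
By (1), $R(z)(x,y)=G_{x-y}(z)-X_{xy}(z)$.

By (1) and (R), $M(z)^{-1}$ is uniformly bounded near an open interval $\mathcal I\supset[0,4d]$. In particular, $M(\lambda)$ is invertible at every $\lambda\in\mathcal I$ where it has a norm limit. By Section 3, $R(z)(x,y)$ is continuous up to $\mathcal I\setminus\mathcal T$ and is $O(\log^2|z-\tau|)$ at thresholds.

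Stone's formula therefore shows that $H$ is purely absolutely continuous on $\mathcal I$. Take $\chi_0\in C_c^\infty(\mathcal I)$ equal to $1$ on $[0,4d]$. Then $P_{ac}=\chi_0(H)$, and
$$(e^{-itH}P_{ac})(x,y)=K_t(x-y)-\frac1\pi\int e^{-it\lambda}\chi_0(\lambda)\operatorname{Im}X_{xy}(\lambda)\,d\lambda.$$

For the lower bound, note that $e^{-itH}\chi_0(H)-e^{-itH_0}\chi_0(H_0)$ is compact. Its entries at $(x+y,y)$ tend to zero as $|y|\to\infty$. So the perturbed $\ell^1\to\ell^\infty$ norm is at least the free one.

For the upper bound, a partition of unity reduces us to the following claim. For each $\lambda_0\in\mathcal I$, and each smooth $\chi$ supported close enough to $\lambda_0$,
$$\sup_{x,y}|(\chi X_{xy})^\vee(t)|\lesssim\langle t\rangle^{-d/3},\qquad t\in\mathbb R.\tag{11}$$

If $d\ge3$, then $u_y\in\mathcal A_{d/3}$ uniformly in $y$ by (7), and $M^{-1}$ is admissible by Lemma 6. This proves (11). **For the rest of the paper, $d=2$.**

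### 5.2 Cancellation, and non-threshold energies

By (5),
$$\int_0^L|K_t(x)|\,dt\lesssim1+\log(L/\langle x\rangle)\qquad(L\ge\langle x\rangle).\tag{12}$$
Integration by parts in $\xi_k$ gives
$$K_t(x+\mathbf e_k)-K_t(x-\mathbf e_k)=\frac{ix_k}{t}K_t(x).$$

Let $x\equiv x'\pmod{2\mathbb Z^2}$ and $m=2+|x-x'|$. Join $x$ to $x'$ by $O(m)$ steps $\pm2\mathbf e_k$, through points of size $O(m\langle x\rangle)$. Together with (5), this gives
$$\int_L^\infty|K_t(x)-K_t(x')|\,dt\lesssim m^2\langle x\rangle/L\qquad(L\ge1).\tag{13}$$
Take $L=m^2\langle x\rangle$ and use (12) for both $x$ and $x'$. We obtain
$$\|G_x-G_{x'}\|_{(2/3)}\lesssim\log(2+|x-x'|).\tag{14}$$

Let $\varpi(\lambda)=\lambda(\lambda-4)(\lambda-8)$. Since $\varpi(h)$ vanishes on $\Theta$, the finitely supported convolution kernel of $\varpi(H_0)$ sums to zero on each class modulo $2\mathbb Z^2$. So $\varpi(H_0)$ is a finite combination of the differences just estimated. Uniformly in $x$,
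$$\int_L^\infty|\varpi(H_0)K_t(x)|\,dt\lesssim\langle x\rangle/L,\qquad\|(\varpi(H_0)G)_x\|_{(2/3)}\lesssim1.\tag{15}$$

The operator $(\varpi(H_0)-\varpi(\lambda))R_0(\lambda)$ is a polynomial in $H_0$ and $\lambda$. Hence $\sup_x\|\chi G_x\|_{(2/3)}<\infty$ for $\chi\in C_c^\infty(\mathbb R\setminus\mathcal T)$. With Lemmas 6 and 7, this proves (11) for $\lambda_0\notin\mathcal T$.

### 5.3 Inversion at a threshold

Fix $\tau\in\mathcal T$. All cutoffs $\chi$ are now supported in $|\lambda-\tau|<1/4$. Let $P$ be the orthogonal projection onto $\operatorname{Ran}B$, with $B$ as in (8), and let $Q=1-P$. Then $P$ is a real symmetric matrix, and $\ker B=\operatorname{Ran}Q$.

Choose $\psi\in C_c^\infty(\{1/2<|\mu|<2\})$ with $\sum_{j\in\mathbb Z}\psi(2^j\mu)^3=1$ for $\mu\ne0$. For $j\ge2$ put $\psi_j(\lambda)=\psi(2^j(\lambda-\tau))$.

Functions $b(2^j(\lambda-\tau))$, with $b$ in a bounded subset of $C_c^\infty$, are uniformly bounded in $\mathcal A_1$. With $\Lambda_j=-j\log2$, this gives
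$$\|\psi_j/\Lambda\|_{(1)}\lesssim j^{-1},\qquad\|\psi_j^3(\Lambda^{-1}-\Lambda_j^{-1})\|_{(1)}\lesssim j^{-2}.\tag{16}$$
The tails $\sum_{k\ge j}\psi_k^3$, extended by $1$ at $\tau$, are dilates of a single bump function. Also $\Lambda_j^{-1}-\Lambda_{j-1}^{-1}=O(j^{-2})$. Summation by parts therefore gives $\sum_j\psi_j^3/\Lambda_j\in\mathcal A_1$. Together with (16), this shows $\chi/\Lambda\in\mathcal A_1$.

It follows that
$$\widetilde M:=M\,(Q+\Lambda^{-1}P)=B+M_\tau Q+\Lambda^{-1}M_\tau P$$
is admissible at $\tau$.

We check that $\widetilde M(\tau)=B+M_\tau(\tau)Q$ is invertible. Suppose $\widetilde M(\tau)f=0$. Then $M(z)(Q+\Lambda(z)^{-1}P)f\to0$ as $z\to\tau$. Since $M(z)^{-1}$ is bounded, $Qf=0$. Then $Bf=0$, so $f=0$. As $\widetilde M(\tau)-U$ is compact, injectivity implies invertibility.

By Lemma 6, $\widetilde M^{-1}$ is admissible at $\tau$, and $M^{-1}=(Q+\Lambda^{-1}P)\widetilde M^{-1}$. Using $M^{\mathsf T}=M$, we obtain
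$$M^{-1}=Q\widetilde M^{-1}Q+\Lambda^{-1}N,\qquad N=P\widetilde M^{-1}+Q(P\widetilde M^{-1})^{\mathsf T}.$$
Near $\tau$, $N$ agrees with a matrix in $\mathcal A_\alpha$, which we also call $N$. Thus
$$X_{xy}=(Qu_x)^{\mathsf T}\widetilde M^{-1}Qu_y+\sum_{a,b}v(a)v(b)\,N_{ab}\,\Lambda^{-1}G_{a-x}G_{b-y}.\tag{17}$$
Lemma 8 below gives (11) for the first term. Lemma 9 gives it for the second, since $\sum_{a,b}v(a)v(b)\|N_{ab}\|_{(\alpha)}<\infty$ by Cauchy–Schwarz.

**Lemma 8.** $\sup_y\|\chi Qu_y\|_{(2/3)}<\infty$.

*Proof.* Write
$$G_{a-y}=\sum_{\theta\in\Theta}g_\theta\,e_\theta(a)+w(a),$$
where the sum is the $2\mathbb Z^2$-periodic function of $a$ that agrees with $G_{a-y}$ on $\{0,1\}^2$. The coefficients $g_\theta$ and the remainder $w$ depend on $\lambda$ and $y$. By (14), $\|w(a)\|_{(2/3)}\lesssim\log(2+|a|)$. So $\|vw\|_{(2/3)}\lesssim1$ uniformly in $y$.

Apply $H_0-\lambda$ in the variable $a$:
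$$\sum_\theta(h(\theta)-\lambda)\,g_\theta\,e_\theta(a)=\delta_{a,y}-((H_0-\lambda)w)(a).$$
Restrict to $a\in\{0,1\}^2$ and invert the $4\times4$ character matrix. This gives $\|\chi\,(h(\theta)-\lambda)g_\theta\|_{(2/3)}\lesssim1$. Hence $\|\chi g_\theta\|_{(2/3)}\lesssim1$ whenever $h(\theta)\ne\tau$. The other terms do not contribute, because $Qve_\theta=0$ when $h(\theta)=\tau$. ∎

**Lemma 9.** *Let $2/3<\alpha<1$. For scalar $F\in\mathcal A_\alpha$,*
$$\sup_{x,y}|(\chi F\Lambda^{-1}G_xG_y)^\vee(t)|\lesssim\|F\|_{(\alpha)}\langle t\rangle^{-2/3}.$$

*Proof.* **Step 1.** We show that
$$\|\psi_jG_x\|_*\lesssim j\quad\text{uniformly in }x.\tag{18}$$
Let $L=2^j\langle x\rangle$. Let $\zeta$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put $k(t)=i\zeta(t/L)K_t(x)$. By (12), $\|\check G_x-k\|_{L^1}\lesssim j$.

Since $i\partial_tK_t=H_0K_t$, the Leibniz rule, (15) and (5) give
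$$\|\varpi(i\partial_t)k\|_{L^1}\lesssim\langle x\rangle/L=2^{-j}.$$
The operator $\varpi(i\partial_t)$ corresponds to multiplication by $\varpi(\lambda)$, and $\|\psi_j/\varpi\|_*\lesssim2^j$. So $\|\check\psi_j*k\|_{L^1}\lesssim1$. This proves (18).

**Step 2.** Let $|t|\ge6$, $2^j\le|t|^{3/4}$ and $|s|\ge|t|/3$. We show that
$$|(\psi_jG_x)^\vee(s)|\lesssim b_j:=|t|^{-2/3}\min\big(2^{-j}|t|^{1/3},\ 2^j|t|^{-1/3}\big)^{1/2}.\tag{19}$$
We have
$$(\psi_jG_x)^\vee(s)=i\int\check\psi_j(u)\,1_{\{u<s\}}K_{s-u}(x)\,du,\qquad|\check\psi_j(u)|\lesssim_n2^{-j}\langle2^{-j}u\rangle^{-n}.$$
The region $|u|>|s|/2$ contributes $O(|t|^{-10})$, which is $O(b_j)$. So we may assume $s>0$ and drop the indicator.

For $|u|\le s/2$, (4) gives
$$|K_{s-u}(x)|\lesssim s^{-1/2}\sum_i\big|2(s-u)-|x_i|\big|^{-1/2}.$$
Integrating against $|\check\psi_j|$ gives $O(s^{-1/2}2^{-j/2})$. This is the first bound in (19).

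For the second bound, take $\phi\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and put $\phi_i=\phi(2^{j+4}\cos\xi_i)$. On the support of $\phi_1\phi_2$ we have $|h-4|\le2^{-j-2}$, so $\psi_j(h)=0$ there. Convolution with $\check\psi_j$ in time inserts the multiplier $\psi_j(h)$. Hence $\check\psi_j*K=\check\psi_j*K'$, where $K'_s$ is the kernel with symbol
$$e^{-ish}(1-\phi_1\phi_2)=e^{-ish}\big[(1-\phi_1)+\phi_1(1-\phi_2)\big].$$

Each of these two terms gives a product of two one-dimensional oscillatory integrals, with amplitudes of uniformly bounded variation. By van der Corput's lemma, each integral is $O(s^{-1/3})$. The one with amplitude $1-\phi_i$ is $O((2^{-j}s)^{-1/2})$, because $|\cos\xi_i|\ge2^{-j-5}$ on its support. Thus $|K'_{s-u}(x)|\lesssim s^{-5/6}2^{j/2}$ for $|u|\le s/2$. This proves (19).

**Step 3.** Normalize $\|F\|_{(\alpha)}=1$ and write
$$\chi F\Lambda^{-1}G_xG_y=\sum_{j\ge2}(\psi_jG_x)\,F_j\,(\psi_jG_y),\qquad F_j=\chi F\psi_j/\Lambda.$$
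By (16), $\|F_j\|_{(\alpha)}\lesssim1/j$. By (18), the $j$th term is $O(j)$, and it is supported on a set of length $O(2^{-j})$. Its transform is therefore $O(j2^{-j})$. This settles $|t|\le6$. For $|t|\ge6$ it bounds the sum over $2^j>|t|^{3/4}$ by $O(|t|^{-3/4}\log|t|)$.

For $2^j\le|t|^{3/4}$, use (6) with $n=3$, together with (18) and (19). The transform of the $j$th term is bounded by a constant times
$$b_j\cdot j^{-1}\cdot j+j^2\cdot j^{-1}|t|^{-\alpha}=b_j+j|t|^{-\alpha}.$$
The $b_j$ decrease geometrically on both sides of $2^j=|t|^{1/3}$, so $\sum_jb_j\lesssim|t|^{-2/3}$. The remaining sum is $O(|t|^{-\alpha}\log^2|t|)$, and $\alpha>2/3$. ∎

This proves (11) at the thresholds and completes the proof of Theorem 3. ∎
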